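\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbf E}
\newcommand{\sfE}{\mathsf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathfrak p}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\bM}{\mathbf M}
\newcommand{\bB}{\mathbf B}
\newcommand{\bX}{\mathbf X}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\by}{\mathbf y}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
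\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\erfc}{erfc}

\begin{document}

\title[Edge universality for polynomials of random matrices]{Edge universality for polynomials of random matrices: from the non-Hermitian Marchenko-Pastur law to general spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the local statistics at the spectral edge for non-normal polynomials in independent complex Wigner matrices, or in matrices with independent entries and their adjoints. For every polynomial that is not a composition, and at all but finitely many points on the boundary of the two-dimensional part of the limiting spectrum, the rescaled eigenvalues converge to the boundary Ginibre point field. Only two moments of the entries have to be Gaussian, and the entries may be discrete. For the non-Hermitian Wishart ensemble with rational aspect ratio there are no exceptional points, so that the multi-critical limit of the associated Dirac matrix is universal. The same holds at the edge for products of independent matrices. The proof exchanges a small part of the structured noise for a Ginibre matrix, after which the correlation functions can be computed.
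\end{abstract}

\maketitle

\section{Introduction and Discussion of Main Results}

This article concerns the complex eigenvalues of a polynomial in several random matrices, on the scale of their mean spacing and close to the boundary of the limiting spectrum. Our aim is to show that the statistics found there depend neither on the distribution of the entries nor on the polynomial.

Our starting point is the non-Hermitian Wishart matrix $Y_1Y_2^*$, where
\begin{equation}\label{Wishart}
Y_{1,2}=\sqrt{1+\tau}\,P\pm\sqrt{1-\tau}\,Q,\qquad \tau\in[0,1),
\end{equation}
and $P,Q$ are independent $N\times(1+\alpha)N$ matrices with entries of variance $1/(2N)$. For complex Gaussian entries, Akemann, Byun and Kang \cite{ABK} proved that the eigenvalues fill an ellipse with density
\begin{equation}\label{density}
\delta(z)=\frac{1}{(1-\tau^2)\sqrt{4|z|^2+(1-\tau^2)^2\alpha^2}}
\end{equation}
with respect to $dA=d^2z/\pi$. At $\tau_c=(1+\alpha)^{-1/2}$ the ellipse passes through the origin, and the spectrum of the Dirac matrix $\left(\begin{smallmatrix}0&Y_1\\Y_2^*&0\end{smallmatrix}\right)$ splits in two. They identified the local limit at this point with the \emph{boundary Ginibre point field} in squared variables. This field is the determinantal process with kernel
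\begin{equation}\label{kernel}
e^{w\bar w'-|w|^2/2-|w'|^2/2}\,\frac12\erfc\Big(\frac{w+\bar w'}{\sqrt2}\Big)
\end{equation}
with respect to $dA$, see \cite{BS}. They also predicted \eqref{kernel} along the whole ellipse. For Gaussian matrices of fixed rectangularity this was confirmed in \cite{BN}. Both works depend on orthogonal Laguerre polynomials.

Beyond integrable ensembles, \eqref{kernel} is known for a single matrix with independent entries \cite{TV,CES} and for its deterministic additive deformations \cite{LZ,CCEJ}. For products, a four moment theorem holds in the bulk, and the edge was left open in \cite{KOV}. For general non-normal polynomials the global law has recently been established \cite{CGH,Han1,CKMYZ,Han2}, while the local results of \cite{EKN,Bulk} concern self-adjoint polynomials. We are not aware of a result on the edge statistics of general non-normal polynomials, even for Gaussian entries.

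We now specify the model. Let $X_1,\dots,X_d$ be Hermitian $N\times N$ matrices and put $\xi_{ab}=\sqrt N\,(X_i(a,b))_{i=1}^d\in\C^d$. Throughout, the vectors $\xi_{ab}$, $a\le b$, are independent and centred, each of their moments is bounded uniformly in $a,b,N$, and
\begin{equation}\label{moments}
\E\,\xi_{ab}\xi_{ab}^*=I,\qquad \E\,\xi_{ab}\xi_{ab}^{T}=0\qquad(a<b).
\end{equation}
A matrix $Y$ with independent centred entries, $\E|Y_{ab}|^2=1/N$, $\E Y_{ab}^2=0$ and bounded moments of $\sqrt NY_{ab}$, equals $(X_1+iX_2)/\sqrt2$ for such a pair. Polynomials in matrices $Y$ and their adjoints are therefore included.

A non-commutative polynomial $\pp$ is called \emph{composite} if $\pp=q\circ\pp_1$ for a univariate $q$ of degree at least two. Let $s=(s_1,\dots,s_d)$ be a free semicircular family. By \cite{CKMYZ}, the spectrum of $\pp(s)$ is the support of the limiting eigenvalue distribution. Point processes are said to converge if they converge in distribution for the vague topology.

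\begin{thm}\label{Thm_poly}
Let $\pp\in\C\langle x_1,\dots,x_d\rangle$ be non-constant and not composite, and let $\Omega$ be the interior of the spectrum of $\pp(s)$. For all but finitely many $z_0\in\partial\Omega$ the following holds. Near $z_0$ the boundary is an analytic arc, with outer unit normal $\bn$ at $z_0$, and there is $\delta>0$ such that the rescaled eigenvalues
\begin{equation}\label{rescale}
w_j=\sqrt{N\delta}\;\frac{\lambda_j-z_0}{\bn}
\end{equation}
of $\pp(X_1,\dots,X_d)$ converge to the boundary Ginibre point field. The exceptional points and $\delta$ do not depend on the distribution of the entries.
\end{thm}

Composite polynomials behave differently. For instance, a boundary point for $Y^2$ collects eigenvalues from two distinct boundary points for $Y$.

We deduce Theorem~\ref{Thm_poly} from a result on block matrices, which also gives $\delta$. For a tuple $a=(a_1,\dots,a_d)$ of $k\times k$ matrices, put
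\[
\Phi(B)=\sum_i a_iBa_i^*,\qquad \Phi^*(B)=\sum_i a_i^*Ba_i,\qquad \Psi(B)=\sum_i a_iBa_i,
\]
and let $r(a)$ be the spectral radius of $\Phi$. Suppose that $r(a)>0$ and that $a$ is \emph{irreducible}, that is, has no non-trivial common invariant subspace. By the Perron-Frobenius theorem \cite{EH}, $r(a)$ is then a simple eigenvalue of $\Phi$ and $\Phi^*$, with positive definite eigenvectors $V$ and $U$ respectively. We normalise them by $\tr UV=1$. We call $a$ \emph{critical} if it is irreducible, $r(a)=1$, the map $1-\Psi$ is invertible, and
\begin{equation}\label{kappa}
\kappa:=\re\tr\big[VU\cdot(1+\Psi)(1-\Psi)^{-1}(VU)\big]>0.
\end{equation}

Let $K(z)$ and $A_i(z)$ be $k\times k$ matrices, holomorphic near $z_0$, and consider
\[
L(z)=K(z)\otimes I-\sum_iA_i(z)\otimes X_i.
\]
We call $z_0$ a \emph{regular edge point} if the equation
\begin{equation}\label{holDyson}
M^{-1}=K-\sum_iA_iMA_i
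\end{equation}
has a holomorphic solution $M(z)$ near $z_0$ such that $a(z)=(M(z)A_i(z))_i$ is critical at $z_0$, and $r(z):=r(a(z))$ satisfies $\partial r(z_0)\neq0$.

\begin{thm}\label{Thm_pencil}
Let $z_0$ be a regular edge point. Then the zeros of $\det L(z)$, in the variable
\begin{equation}\label{w}
w=-\sqrt{N/\kappa}\;\partial r(z_0)\,(z-z_0),
\end{equation}
converge to the boundary Ginibre point field. Thus \eqref{rescale} applies with $\delta=|\partial r(z_0)|^2/\kappa$ and with $\bn$ the direction of $-\nabla r(z_0)$.
\end{thm}

For the ensembles mentioned at the outset there are no exceptional points.

\begin{cor}\label{Cor}
\textup{(i)} Let $\alpha\ge0$ be rational, and let $N\to\infty$ through integers with $\alpha N\in\mathbb Z$. Suppose that $\sqrt{2N}P$ and $\sqrt{2N}Q$ in \eqref{Wishart} have independent centred entries $\chi$ with $\E|\chi|^2=1$, $\E\chi^2=0$ and uniformly bounded moments. At every boundary point $z_0$ of the ellipse, the eigenvalues of $Y_1Y_2^*$, rescaled by \eqref{rescale} with $\delta=\delta(z_0)$ from \eqref{density}, converge to the boundary Ginibre point field.

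In particular, let $\alpha>0$ and $\tau=\tau_c$, and choose one point from each pair $\pm\sqrt{\lambda_j}$ of Dirac eigenvalues by a fair coin. After multiplication by $(N\delta(0))^{1/4}$, these points converge to the multi-critical process of \cite[Theorem 3]{ABK}.

\textup{(ii)} For a product of $l$ independent square matrices $Y$ as above, the conclusion of Theorem~\ref{Thm_poly} holds at every point of the unit circle, with $\delta=1/l$.
\end{cor}

Section~\ref{Sec_prelim} collects facts on the free limit. In Section~\ref{Sec_global} we deduce Theorem~\ref{Thm_poly} and Corollary~\ref{Cor} from Theorem~\ref{Thm_pencil}, which is proved in Section~\ref{Sec_local}.

Several ingredients have precedents. Our local law is a discrete version of the method of characteristics, cf.\ \cite{vSW}. Comparison of regularised determinants at the edge goes back to \cite{TV,CES}, and interpolation along edge-preserving paths to \cite{LS,CCEJ}. The gain from symmetry and from regular observables in Lemma~\ref{Lem_gauss} is in the spirit of \cite{EKS,ETH}. Partial Schur decompositions were combined with dualities in \cite{LZ,MO}.

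\begin{rem}
We do not treat real entries, the bulk, or the exceptional points. We prove convergence of point processes and make no claim about their correlation functions.
\end{rem}

\section{Preliminaries}\label{Sec_prelim}

We write $\Delta=\partial\bar\partial$, and $Z\prec y$ if $\|Z\|_{L^q}\le C_{q,c}N^cy$ for all $q\ge1$ and $c>0$. Small matrices $B$ are identified with $B\otimes I$. Their trace is $\tr$, and that of large matrices is $\Tr$. For a matrix $T$ with $2k\times2k$ blocks $T_{ab}$ we put $\av{T}=N^{-1}\sum_aT_{aa}$.

If \eqref{holDyson} holds, then $ML=L_a$, where
\begin{equation}\label{La}
L_a:=I+\sum_ia_i^2-\sum_ia_i\otimes X_i.
\end{equation}
It therefore suffices to study matrices of this form. Put
\[
J=\begin{pmatrix}0&I\\I&0\end{pmatrix},\quad \ba_i=\begin{pmatrix}0&a_i\\a_i^*&0\end{pmatrix},\quad \cS(B)=\sum_i\ba_iB\ba_i,\quad \bX=\sum_i\ba_i\otimes X_i,
\]
\[
H=\begin{pmatrix}0&L_a\\L_a^*&0\end{pmatrix}=J+\cS(J)-\bX,\qquad G(\eta)=(H-i\eta)^{-1},
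\]
and $v_\eta=\log\det(L_a^*L_a+\eta^2)$. A $2k\times2k$ matrix is called \emph{even} if it is block diagonal and \emph{odd} if it is block off-diagonal. The map $\cS$ preserves parity, and so does
\[
\cL(B):=B-\cS(JBJ).
\]
Indeed, $\cL$ acts as $1-\Phi$ on the upper left block, as $1-\Phi^*$ on the lower right block, and as $1-\Psi$ and $B\mapsto((1-\Psi)B^*)^*$ on the other two. For critical $a$ we thus have
\begin{equation}\label{range}
\operatorname{ran}\cL=\{B:\ \tr(UB_{11})=\tr(VB_{22})=0\},
\end{equation}
which contains all odd matrices.

The Dyson equation with spectral parameter $\bB$ reads
\begin{equation}\label{Dyson}
\bM^{-1}=J+\cS(J)-\bB-\cS(\bM).
\end{equation}
For $\bM^{-1}=J-F$ with $F$ small it becomes $\bB=\cL F-\cS(J(FJ)^2+J(FJ)^3+\cdots)$. Given any positive $U,V$, let $F_1=\diag(V,U)$, and let $F_2$ be the odd Hermitian matrix with upper right block $\Theta=(1-\Psi)^{-1}\Psi(VU)$. For $F=xF_1+x^2F_2+x^3F_3$ the terms of order $x^2$ cancel, and
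\begin{equation}\label{expansion}
\bB=x\,\cL F_1+x^3\big(\cL F_3-\cS(T)\big)+O(x^4),
\end{equation}
where $T=\diag(UVU+U\Theta+\Theta^*U,\ VUV+\Theta V+V\Theta^*)$. Both $\tr(VT_{11})$ and $\tr(UT_{22})$ equal the expression in \eqref{kappa}.

An $N$-dependent tuple is called \emph{near-critical} if it converges to a critical tuple and $r(a)=1+O(N^{-1/2})$.

\begin{lem}\label{Lem_Dyson}
Let $a$ be near-critical and $\rho=N^{-1/4+\eps}$, where $0<\eps<1/100$. Then \eqref{Dyson} has a solution $(\bM,\bB)$ with
\[
\bM=J+O(\rho),\qquad \im\bM\asymp\rho I,\qquad \bB=O(\rho^3),\qquad \im\bB\asymp\rho^3I.
\]
\end{lem}

\begin{proof}
Suppose first that $r(a)=1$, and let $U,V$ be the Perron vectors. Then $\cL F_1=0$. By \eqref{range} there is a bounded even Hermitian $F_3$ with
\[
\cL F_3-\cS(T)=-\kappa\diag(I/\tr U,\ I/\tr V).
\]
Take $x=i\rho$ and define $\bB$ by \eqref{Dyson}. The claim follows from \eqref{expansion}. In general we use the matrix $\bM$ constructed for $a/\sqrt{r(a)}$. This changes $\bB$ by $O(\rho N^{-1/2})=o(\rho^3)$.
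\end{proof}

A superscript ``free'' means that $X_i$ is replaced by $s_i=\ell_i+\ell_i^*$, where $\ell_i$ are the creation operators on the full Fock space. Let $\sfE$ be the matrix-valued vacuum expectation. Then $\bM=\sfE(H^\free-x)^{-1}$ solves \eqref{Dyson} with $\bB=x$, see \cite[Chapter 9]{MS}. If $H^\free$ is invertible, this remains true near $x=0$ by analyticity.

\begin{lem}\label{Lem_free}
\textup{(i)} We have $r(a)<1$ if and only if $L_a^\free$ is invertible and $\sfE(L_a^\free)^{-1}=I$.

\textup{(ii)} Let $a$ be critical and let $L_t$ be the operator $L^\free$ of the tuple $\sqrt{1-t}\,a$. Put $V_t=(1-(1-t)\Phi)^{-1}(I)$ and $\sigma=\tr U\tr V$. As $t\downarrow0$,
\[
\|L_t^{-1}\|\lesssim t^{-2},\qquad \tr\sfE(L_t^*L_t)^{-1}=\tr V_t\sim\frac\sigma t,\qquad \tr\sfE(L_t^*L_t)^{-2}\sim\frac{\kappa\sigma^2}{t^4}.
\]
\end{lem}

\begin{proof}
Since $\ell_i^*\ell_j=\delta_{ij}$, we have the factorisation (cf.\ \cite{Leh})
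\[
L_a^\free=(I-R')(I-R),\qquad R=\sum_ia_i\otimes\ell_i,\quad R'=\sum_ia_i\otimes\ell_i^*.
\]
Here $\|R^n\|^2=\|\Phi^{*n}(I)\|$ and $\|R'^n\|^2=\|\Phi^n(I)\|$. The Neumann series give the ``only if'' part of (i) and the norm bound in (ii). For the converse, the first order in $x$ of \eqref{Dyson} shows that the positive definite matrix $V'=\sfE(L^*L)^{-1}$ satisfies $V'-\Phi(V')=I$. Hence $r(a)<1$.

For (ii), expand \eqref{Dyson} with $\bB=x$ for the tuple $\sqrt{1-t}\,a$. We find $F_1=\diag(V_t,U_t)$ with $U_t=(1-(1-t)\Phi^*)^{-1}(I)$, then $F_2$ as above, and $\cL F_3=\cS(T)$. The coefficients of $x$ and $x^3$ in the lower right block of $\bM$ are $V_t$ and $(1-(1-t)\Phi)^{-1}(T_{22})$. They equal $\sfE(L_t^*L_t)^{-1}$ and $\sfE(L_t^*L_t)^{-2}$. The trace of the second is $\tr(U_tT_{22})$, which is the expression \eqref{kappa} formed with $V_t,U_t$ and $(1-t)\Psi$. Finally, $tV_t\to(\tr U)V$ and $tU_t\to(\tr V)U$, since the eigenvalue $1$ is simple.
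\end{proof}

\section{The limiting spectrum and its regular edge points}\label{Sec_global}

In this section we take Theorem~\ref{Thm_pencil} for granted.

\subsection{General polynomials}

\begin{proof}[Proof of Theorem~\ref{Thm_poly}]
We may assume $\pp(0)=0$. We linearise $\pp$ and show that all but finitely many points of $\partial\Omega$ are regular edge points.

\medskip\noindent\textit{Step 1. Linearisation.} Take a minimal realisation $\pp=c^*(I-\sum_iA_i^0x_i)^{-1}\sum_jb_jx_j$. The matrices $A_i^0$ are jointly nilpotent. For $z\ne0$ put $K=I$ and $A_i(z)=A_i^0+b_ic^*/z$. Schur complements show that
\[
\det(z-\pp(X))=z^N\det L(z),
\]
and that $z-\pp(s)$ is invertible exactly when $L^\free(z)$ is.

We use two algebraic results. First, $L(z)$ is the pencil of a minimal realisation of $(1-\pp/z)^{-1}$, and such a pencil is irreducible if $1-\pp/z$ is not a product of two non-constant polynomials \cite{HKV,HKMV}. Second, if $\pp-z$ is such a product for infinitely many $z$, then $\pp$ is composite \cite{Vol}. Hence $A(z)=(A_i(z))_i$ is irreducible for all but finitely many $z$.

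If $M$ solves \eqref{holDyson}, then $M=I+\sum a_i^2$ and $A_i=M^{-1}a_i$. Every invariant subspace of $a$ is thus invariant under $A$, so $a(z)$ is irreducible as well.

\medskip\noindent\textit{Step 2. The resolvent set.} If $L^\free(z)$ is invertible, then $M(z)=\sfE L^\free(z)^{-1}$ solves \eqref{holDyson}, by the Dyson equation for its Hermitisation at $x=0$. By Lemma~\ref{Lem_free}(i), a point $z\neq0$ therefore lies in the resolvent set if and only if \eqref{holDyson} has a solution with $r<1$. So the spectrum is semialgebraic. Apart from finitely many points, $\partial\Omega$ is locally an analytic arc with $\Omega$ on one side and the resolvent set on the other.

By the Cauchy-Schwarz inequality, the spectral radius of $\Psi$ is at most $r$. Hence $1-\Psi$ is invertible on the resolvent set. The linearisation of \eqref{holDyson} in the direction $BM$ is $-M^{-1}(1-\Psi)B$, so $M(z)$ is a non-degenerate solution of a polynomial system. On each of the finitely many components of the resolvent set, $M$ and $\det(1-\Psi)$ are therefore algebraic functions. Outside a finite subset of $\partial\Omega$, the function $M$ continues holomorphically across the arc, and $1-\Psi$ stays invertible.

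At such a point $r(z_0)\le1$ by continuity, and $r(z_0)=1$ because $z_0$ belongs to the spectrum. Near $z_0$ the function $r$ is real analytic, being a simple eigenvalue. Its logarithm is subharmonic, since it is the locally uniform limit of
\[
\frac1n\log\sum_{i_1,\dots,i_n}\|a_{i_1}(z)\cdots a_{i_n}(z)\|_{\HS}^2.
\]
As $r<1$ on the outer side of the arc, Hopf's lemma shows that $-\nabla r(z_0)$ is a non-zero outer normal.

\medskip\noindent\textit{Step 3. Positivity of $\kappa$.} After a similarity, which does not change $\kappa$, we may assume that $U=I$, that is, $\sum a_i^*a_i=I$. Put $Z=(1-\Psi)^{-1}V$ and $Z'=\Psi(Z)=Z-V$. Expanding the squares gives
\[
\kappa=\|Z\|_\HS^2-\|Z'\|_\HS^2=\sum_i\|a_iZ-Z'a_i^*\|_\HS^2\ \ge0.
\]
Suppose that $\kappa=0$. Then $a_iZ=Z'a_i^*$ for all $i$, and so
\[
MZ-Z'M^*=Z+\Phi(Z')-Z'-\Phi(Z)=V-\Phi(V)=0.
\]
It follows that $A_iZ=Z(M^*)^{-1}A_i^*M^*$. The range of $Z\neq0$ is invariant under $A$, so $Z$ is invertible. Thus the tuples $A(z_0)$ and $A(z_0)^*=(A_i(z_0)^*)_i$ are similar.

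The zero set of $\kappa$ on $\partial\Omega$ is semialgebraic. If it were infinite, it would contain an arc. Let $z\mapsto z^\dagger$ be the Schwarz reflection in this arc. Every word has the same trace in $A(z)$ and in $A(z^\dagger)^*$ on the arc, hence near it, by holomorphy. Irreducible tuples with the same traces of words are similar. So $L^\free(z)$ is invertible exactly when $L^\free(z^\dagger)$ is. This is impossible, since one side of the arc lies in $\Omega$ and the other in the resolvent set.

Hence $\kappa>0$ at all but finitely many points, and Theorem~\ref{Thm_pencil} applies.
\end{proof}

\subsection{The Wishart ensemble and products}

\begin{proof}[Proof of Corollary~\ref{Cor}]
(i) Write $p=1+\alpha=k_2/k_1$ in lowest terms, and cut $P,Q$ into square blocks of size $N/k_1$. Then
\[
L(z)=\begin{pmatrix}z&-Y_1\\-Y_2^*&1\end{pmatrix}
\]
is of the required form, with $k=k_1+k_2$ and with $N/k_1$ in place of $N$. Its determinant is $\det(z-Y_1Y_2^*)$. The $A_i$ span all block off-diagonal matrices, and
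\[
\sum_iA_iBA_i^*=k_1^{-1}\diag\big((\tr B_{22})I,\ (\tr B_{11})I\big),\qquad \sum_iA_iBA_i=\tau\sum_iA_iBA_i^*.
\]
For $M=\diag(m_1I,m_2I)$, equation \eqref{holDyson} reads $1/m_1=z-\tau pm_2$ and $1/m_2=1-\tau m_1$. In terms of $\omega=\sqrt p\,m_1m_2$, it is solved by $m_2=1+\tau\omega/\sqrt p$ and
\[
z=\tau(1+p)+\sqrt p\,(\omega^{-1}+\tau^2\omega).
\]
The tuple $a$ is irreducible and $r=|\omega|$. The circle $|\omega|=1$ parametrises the ellipse of \cite{ABK}, and on it $|\partial r|^{-1}=2\sqrt p\,|1-\tau^2\omega^2|$.

The map $\Psi$ takes values in the matrices $\diag(b_1I,b_2I)$, and acts on them by $(b_1,b_2)\mapsto\tau\omega(\sqrt p\,b_2,\,b_1/\sqrt p)$. Its non-zero eigenvalues are thus among $\pm\tau\omega$, so $1-\Psi$ is invertible. Since $\Phi$ exchanges the two blocks, $VU=\diag(I/2k_1,\,I/2k_2)$. Therefore
\[
\kappa=\frac1{4k_1p}\re\frac{(1+p)(1+\tau^2\omega^2)+4\sqrt p\,\tau\omega}{1-\tau^2\omega^2}
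=\frac{(1-\tau^2)\,\varpi}{4k_1p\,|1-\tau^2\omega^2|^2},
\]
where
\[
\varpi=(1+p)(1+\tau^2)+4\sqrt p\,\tau\re\omega>0.
\]
On the ellipse one has $\varpi^2=4|z|^2+(1-\tau^2)^2\alpha^2$. Hence $|\partial r|^2/\kappa=k_1\delta(z)$, as required.

For $\tau=\tau_c$ the origin corresponds to $\omega=-1$, with $\bn=-1$. Taking square roots with random signs is continuous on locally finite configurations. The limit is thus the same as for Gaussian entries.

(ii) Take $K=\diag(z,1,\dots,1)$ and place the $l$ factors cyclically above the diagonal. Then $\Psi=0$, $M=K^{-1}$ and $r=|z|^{-2/l}$. On $|z|=1$ we have $VU=I/l$, so $\kappa=1/l$ and $\delta=1/l$.
\end{proof}

\section{Local statistics at the edge}\label{Sec_local}

\subsection{Heuristic considerations}
Adding Gaussian noise to $L_a$ changes the edge statistics after a time of order $N^{-1/2}$. To leading order, the noise acts only through the number $\tr U\dot\Phi(V)$, where $\dot\Phi$ is its covariance. Two noises for which this number agrees should differ by a relative error $N^{-1/4}$, but a parity argument reduces the error to $N^{-1/2}$. We can therefore trade the structured noise for a Ginibre matrix during an almost macroscopic time $t=N^{-\gamma}$.

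The same argument moves the dependence on $z$ into the amplitude of the Ginibre matrix. What remains is the product of a Ginibre matrix and an independent, well-conditioned matrix, whose correlation functions can be computed. We now make each of these steps rigorous.

\subsection{A local law at the edge}

\begin{lem}\label{Lem_local}
Let $a$ be near-critical and $0<\eps<1/100$. Uniformly for $N^{-3/4-\eps}\le\eta\le N^{-3/4}$, all entries of $G(\eta)-J$ are $O_\prec(N^{-1/4+5\eps})$.
\end{lem}

\begin{proof}
Take $\rho,\bM,\bB$ from Lemma~\ref{Lem_Dyson}, and write $\mathbf V=\im\bM$. We add the indices $1,\dots,N$ one at a time, and represent the missing ones by a deterministic shift. Let $H_n$ be the minor of $H$ on the first $n$ indices, and put
\[
\bB_n=\bB+\Big(1-\frac nN\Big)\cS(\bM),\qquad G_n=(H_n-\bB_n)^{-1},\qquad D_n=\av{G_n}-\frac nN\bM.
\]
Since $\cS(\mathbf V)\asymp\rho I$, for a small constant $c_0$ we have
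\begin{equation}\label{ImB}
\im\bB_n\ge\theta_n\cS(\mathbf V),\qquad \theta_n:=c_0\rho^2+1-n/N.
\end{equation}
Set $\psi_n^2=1/(N\theta_n)$ and $b_n=\psi_n^2/\rho$. Then $\psi_n\lesssim\rho N^{-2\eps}$ and $\sum_n\psi_n^2\lesssim\log N$.

We stop at the first $n$ with $\|D_n\|>N^\eps b_n$. Before that time, $\im\av{G_n}\le(1+CN^{-3\eps})\mathbf V$. The Ward identities
\begin{equation}\label{Ward}
G_n(\im\bB_n)G_n^*=G_n^*(\im\bB_n)G_n=\im G_n
\end{equation}
then give $\|G_n\|\lesssim Nb_n$ and $\|G_n\|_\HS\lesssim N\psi_n$.

\medskip\noindent\textit{Step 1. Adding one index.} We drop the subscript $n$ from $G,D,\psi,b$ and condition on $H_n$. The matrix $G'=(H_n-\bB_{n+1})^{-1}$ obeys the same norm bounds as $G$, and
\begin{equation}\label{shift}
\av{G'}=\av G-N^{-1}\av{G\cS(\bM)G}+O(\psi^2b)=\av G+O(\psi^2).
\end{equation}
Let $\by$ be the new block column of $\bX$ above the diagonal, and $\by_0$ the new diagonal block. By the Schur complement formula, the new diagonal block of $G_{n+1}$ is
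\[
\Xi=\big(J+\cS(J)-\bB_{n+1}-\by_0-\by^*G'\by\big)^{-1},
\]
and
\begin{equation}\label{update}
\av{G_{n+1}}=\av{G'}+N^{-1}\Xi+\av{G'\by\,\Xi\,\by^*G'}.
\end{equation}

For deterministic $T$, the standard bounds on quadratic forms \cite[Chapter 7]{EY} give $\by^*T\by=\cS\av T+O_\prec(\|T\|_\HS/N)$, with a centred error. Together with \eqref{Dyson}, this yields
\begin{equation}\label{Xi}
\Xi=\bM+D^\sharp+\Xi_0+O_\prec(\psi^2),\qquad D^\sharp:=\bM\cS(D)\bM,
\end{equation}
where $\Xi_0\prec\psi$ is centred. Events of negligible probability do not affect this, since $\|\Xi\|\lesssim\rho^{-3}$.

Each entry of the last term in \eqref{update} has the form $\tr(\Xi\cdot N^{-1}\by^*G'EG'\by)$ with a constant matrix $E$. The second factor has mean $O(\psi^2)$ and fluctuation $O_\prec(\psi b)$. Moreover, $\E\,\by B\by^*=\cS(B)/N$ for constant $B$. We insert \eqref{shift} and \eqref{Xi} into \eqref{update}. The terms containing $\cS(\bM)$ cancel, and
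\begin{equation}\label{recursion}
D_{n+1}=D_n+\frac1N\Big(D_n^\sharp+\av{G_n\cS(D_n^\sharp)G_n}\Big)+\chi_n+O_\prec(\psi_n^2b_n),
\end{equation}
with martingale differences $\chi_n\prec\psi_nb_n$. By Burkholder's inequality, the last two terms, summed up to time $n$, are $O_\prec(b_n)$.

\medskip\noindent\textit{Step 2. Gronwall's inequality.} We use the norm $|D|_*=\|\mathbf V^{-1/2}D\mathbf V^{-1/2}\|\asymp\|D\|/\rho$. The Cauchy-Schwarz inequality gives
\[
|e^*\cS(D)f|^2\le|D|_*^2\,\big(e^*\cS(\mathbf V)e\big)\big(f^*\cS(\mathbf V)f\big)
\]
for all vectors $e,f$. By \eqref{Dyson}, both $\bM\cS(\mathbf V)\bM^*$ and $\bM^*\cS(\mathbf V)\bM$ are at most $\mathbf V$. Hence $|D^\sharp|_*\le|D|_*$. In the same way, \eqref{ImB} and \eqref{Ward} give
\[
\big|\av{G_n\cS(D^\sharp)G_n}\big|_*\le(1+CN^{-3\eps})\,\theta_n^{-1}|D|_*.
\]

The linear term in \eqref{recursion} thus has norm at most $\lambda_n=N^{-1}+(1+CN^{-3\eps})\psi_n^2$. We have $\sum\lambda_n\lesssim\log N$ and
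\[
\prod_{j<i<n}(1+\lambda_i)\lesssim\theta_j/\theta_n=b_n/b_j.
\]
Since $D_0=0$, the discrete Gronwall inequality gives $\|D_n\|\prec b_n$ up to and including the stopping time. So stopping occurs with probability $O(N^{-q})$ for every $q$.

\medskip\noindent\textit{Step 3. Entries.} The order of the indices is arbitrary. By \eqref{Xi}, all diagonal blocks of $G_{N-1}$ and $G_N$ are therefore $J+O_\prec(\rho)$. By \eqref{Ward}, their rows and columns have norm $O_\prec(1/\rho)$, and the same holds for $G'$ in the last step. The off-diagonal blocks of $G_N$ are blocks of $G'\by\,\Xi$ or $\Xi\,\by^*G'$, so they are $O_\prec(N^{-1/2}/\rho)=O_\prec(\rho)$.

Finally,
\[
G(\eta)-G_N=G(\eta)(i\eta-\bB)G_N=G_N(i\eta-\bB)G(\eta).
\]
As $\|i\eta-\bB\|\lesssim\rho^3\le N^{4\eps}\eta$, the rows of $G(\eta)$ have norm $O_\prec(N^{4\eps}/\rho)$. The entries of $G(\eta)-G_N$ are then $O_\prec(N^{4\eps}\rho)$.
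\end{proof}

\subsection{Comparison of ensembles}

Fix a small $\eps>0$ and put $\eta_0=N^{-3/4-\eps}$. We consider tuples depending holomorphically on $w$ in a fixed disc, and functionals
\begin{equation}\label{F}
\mathcal F=h\Big(\int v_\eta(w)\,d\varrho(w,\eta)\Big).
\end{equation}
Here $h$ is smooth and bounded, with bounded derivatives. The signed measure $\varrho$ is either $\Delta\varphi\,dA\otimes\delta_{\eta_0}$ with $\varphi\in C_c^\infty(\C)$, or $\delta_{(w,2\eta_0)}-\delta_{(w,\eta_0)}$. In both cases $\varrho$ annihilates harmonic functions of $w$. Constants $C$ in exponents are absolute.

\begin{lem}\label{Lem_Lind}
For the tuples $a(z)$ of Theorem~\ref{Thm_pencil}, in the variable \eqref{w}, replacing the $X_i$ by independent GUE matrices changes $\E\mathcal F$ by $O(N^{-1/4+C\eps})$.
\end{lem}

\begin{proof}
Put $\Lambda=N^{-1/4+5\eps}$. Lemma~\ref{Lem_local} applies to every ensemble satisfying \eqref{moments}. By a resolvent expansion, it remains true if one or two vectors $\xi_{ab}$ are multiplied by numbers in $[-1,1]$.

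A derivative of $v_\eta$ in the real coordinates of the entries of the $X_i$ is a fixed polynomial in the $\ba_i$ and in a bounded number of blocks of $G$. Up to $O_\prec(\Lambda)$, it equals its value at $G=J$ and $z=z_0$. This value does not depend on $(w,\eta)$ and is annihilated by $\varrho$. So all derivatives of $\mathcal F$ of orders one to six are $O_\prec(\Lambda)$.

We replace the vectors $\xi_{ab}$ one at a time, expanding around $\xi_{ab}=0$. The diagonal contributes $O_\prec(N\cdot N^{-1}\Lambda)$. For $a<b$ the first two orders cancel, and the fourth-order remainders contribute $O_\prec(N^2\cdot N^{-2}\Lambda)$.

It remains to bound $\E f$, where $f$ is a third derivative in the entries $(a,b)$, taken at $\xi_{ab}=0$. The functional $\mathcal F$ does not change if the off-diagonal entries in row and column $a$ change sign. Hence $f$ is an odd function of the vectors $\xi_{ac}$, $c\ne a,b$. Replace these vectors one at a time by their negatives, which have the same first two moments. This gives $2|\E f|\prec N\cdot N^{-3/2}\Lambda$. The third-order terms thus contribute $O_\prec(N^2\cdot N^{-3/2}\cdot N^{-1/2}\Lambda)$.
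\end{proof}

From now on the $X_i$ are GUE matrices. For two points $w,w'$ we put
\[
\cS_{ww'}(B)=\sum_i\ba_i(w)B\ba_i(w'),\qquad \Phi_{ww'}(B)=\sum_ia_i(w)Ba_i(w')^*.
\]
The next lemma is the main step.

\begin{lem}\label{Lem_gauss}
Let the tuples $a(u,w)$ be holomorphic in $w$ and $C^1$ in a real parameter $u$, and let them converge uniformly to a critical tuple as $N\to\infty$. Suppose that $r(a(u,0))=1$ and $\cS_{ww'}=\cS_{00}+O(N^{-1/2})$. Let $U,V$ be the Perron vectors of $a(u,0)$. Then, with a dot denoting $\partial_u$,
\[
\Big|\frac{d}{du}\E\mathcal F\Big|\lesssim N^{C\eps}\sup_{w,w'}\Big(\|\dot\cS_{ww'}\|+N^{1/2}\big|\tr U\dot\Phi_{ww'}(V)\big|\Big).
\]
\end{lem}

\begin{proof}
Put $\beta=N^{-1/4}$. For each point $(w,\eta)$ write $g=\beta^3G$ and $D=\av G-J$. A \emph{chain} is one of the quantities
\[
\Tr(g_1B_1\cdots g_lB_l)\quad(l\ge2),\qquad \beta^{-1}\tr(D_1B_1)\quad(l=1).
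\]
The points are arbitrary, and the \emph{insertions} $B_j$ are bounded constant matrices, each even or odd. A \emph{diagram} is a product of $h^{(q)}(\int v\,d\varrho)$, for some $q\ge1$, and a bounded number of chains. Its parity is that of the number of odd insertions. Lemma~\ref{Lem_local} and $\|G\|_\HS^2=\Tr\im G/\eta$ show that every diagram is $O_\prec(N^{C\eps})$.

Any parity-preserving linear map can be written as $B\mapsto\sum_jE_j\tr(E_j'B)$, where $E_j$ and $E_j'$ have equal parity. With this notation for $\cS_{ww'}$, the Gaussian contraction rules are
\begin{equation}\label{rules}
\begin{split}
\E\,\bX_wT\bX_{w'}&=\cS_{ww'}\av T,\\
\E\Tr(\bX_wT)\Tr(\bX_{w'}T')&=\frac1N\sum_j\Tr(E_j'TE_jT').
\end{split}
\end{equation}

\medskip\noindent\textit{Step 1. Expansion of an insertion.} Let $\cL$ be the operator of $a(u,0)$, and let $\cD(B)$ be a diagram with a marked insertion $B$. We claim that
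\begin{equation}\label{loop}
\E\,\cD(\cL B)=\beta\sum\E\,\cD'+O(\beta^2N^{C\eps}),
\end{equation}
where the sum is a bounded linear combination, or $\varrho$-integral, of diagrams of the opposite parity.

Suppose first that $B$ lies in a chain $\Tr(\cdots G'BG\cdots)$ of length at least two. Substitute
\[
G=J+J\big(\bX-\cS(J)+i\eta\big)G.
\]
The term with $\eta$ is $O_\prec(\beta^3N^{C\eps})$. The first term $J$ removes one resolvent and gives a factor $\beta^3$. If only one resolvent is left, its trace $\Tr(g'\,\cdot)$ is $O_\prec(\beta^{-1})$. So this term is $O_\prec(\beta^2N^{C\eps})$ in all cases.

We integrate by parts in $\bX$, using that a variation $\tilde\bX$ of $\bX$ changes $G$ by $G\tilde\bX G$ and $v$ by $-\Tr G\tilde\bX$. There are three kinds of contractions.
\begin{itemize}
\item The contraction with $G$ itself gives $G'BJ\cS\av GG$. Combined with the term $-\cS(J)$, it leaves $G'BJ\cS(D)G$. This is $\beta$ times a sum of diagrams.
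\item The contraction with $G'$ gives $G'\cS_{w'w}(JBJ)G+G'\cS_{w'w}(D'BJ)G$. The first term is $\cD(\cS_{00}(JBJ))+O_\prec(\beta^2N^{C\eps})$, and we move it to the left-hand side. The second is $\beta$ times a sum of diagrams.
\item Any other contraction splits the chain into two chains of length at least two, or merges it with another chain, or differentiates $h^{(q)}$. By \eqref{rules}, it creates one more resolvent and a factor $1/N$. The net factor is $\beta^{-3}/N=\beta$.
\end{itemize}
In each term of order $\beta$, the insertions have been multiplied by one matrix $J$ and by one pair $E_j,E_j'$. So the parity has changed.

If $B$ lies in a chain of length one, the same substitution and the contraction with $G$ turn $\tr(DB)$ into
\[
\tr\big(BJ\cS(D)\av G\big)=\tr\big(D\,\cS(JBJ)\big)+\tr\big(BJ\cS(D)D\big).
\]
The term with $\eta$ contributes $O_\prec(\beta^2N^{C\eps})$, and the other contractions are of the third kind. This proves \eqref{loop}.

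An odd diagram has an odd insertion, which lies in $\operatorname{ran}\cL$ by \eqref{range}. By \eqref{loop}, its expectation is $O(\beta N^{C\eps})$. Applying \eqref{loop} once more, we obtain
\begin{equation}\label{gain}
\E\,\cD=O(\beta^2N^{C\eps})\quad\text{for every even $\cD$ with an insertion in }\operatorname{ran}\cL.
\end{equation}

\medskip\noindent\textit{Step 2. The derivative.} Write $\dot\cS_{ww'}(B)=\sum_jE_j\tr(E_j'B)$. Gaussian interpolation gives
\begin{align*}
\frac d{du}\E\mathcal F={}&\E\,h'\int\Big(N\tr\big(\av G\dot\cS_{ww}(J)\big)-\frac N2\tr\big(\av G\dot\cS_{ww}\av G\big)\Big)d\varrho\\
&+\frac1{2N}\,\E\,h''\iint\sum_j\Tr(E_j'GE_jG')\,d\varrho\,d\varrho'.
\end{align*}
The first integrand equals $-\frac N2\tr(D\dot\cS_{ww}D)+N\partial_u\re\sum_i\tr a_i(w)^2$. Its last term is harmonic in $w$ and drops out. Thus the derivative is $\beta^{-2}$ times a combination of even diagrams, each with two insertions $E_j,E_j'$.

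Expand these insertions in a basis made of even and odd elements of $\operatorname{ran}\cL$, and of two even matrices dual to $\diag(U,0)$ and $\diag(0,V)$. Terms with an insertion in $\operatorname{ran}\cL$ contribute $O(N^{C\eps}\|\dot\cS_{ww'}\|)$, by \eqref{gain}. The coefficients of the four remaining terms are $0$, $0$, $\tr U\dot\Phi_{ww'}(V)$ and $\tr U\dot\Phi_{w'w}(V)$. The lemma follows.
\end{proof}

\subsection{A Ginibre matrix times a deterministic matrix}

A Gaussian matrix is called \emph{standard} if its entries are independent complex Gaussians of variance one.

\begin{lem}\label{Lem_product}
Let $\Gamma$ be standard of size $n\times n$, and let $\mathsf C$ be invertible and deterministic, with singular values $c_i$. Put $m=1/\sum c_i^4$, and suppose that
\[
\sqrt m\,\Big(\sum c_i^2-1\Big)\to0,\qquad \sqrt m\,\max c_i^2\to0.
\]
Then the points $\sqrt m(\lambda_j-1)$, where $\lambda_j$ are the eigenvalues of $\mathsf C\Gamma$, converge to the boundary Ginibre point field.
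\end{lem}

\begin{proof}
The hypotheses imply $m\to\infty$. We show that the correlation functions have limits that do not depend on $\mathsf C$.

The matrix $\mathsf C\Gamma$ has independent Gaussian columns of covariance $\Sigma=\mathsf C\mathsf C^*$. In a unitary basis starting with an eigenvector $e$, it takes the form $\left(\begin{smallmatrix}\lambda&*\\0&Z\end{smallmatrix}\right)$. This change of variables has Jacobian $|\det(Z-\lambda)|^2$. The first column has density $\pi^{-n}(\det\Sigma)^{-1}e^{-|\lambda|^2e^*\Sigma^{-1}e}$. After integrating out the rest of the first row, $Z$ has independent Gaussian columns whose covariance is the compression of $\Sigma$ to $e^\perp$.

Let $p_\Sigma$ be the density of the squared norm of a column. In polar coordinates,
\[
p_\Sigma(x)=\frac{x^{n-1}}{(n-1)!\det\Sigma}\int e^{-x\,e^*\Sigma^{-1}e}\,de,
\]
where $de$ is the uniform probability measure on the sphere. The projective space has volume $\pi^{n-1}/(n-1)!$. Iterating the decomposition $l$ times, we find that the $l$-point correlation function with respect to $dA$ is
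\begin{equation}\label{corr}
\prod_{i<j}\Big|1-\frac{\lambda_j}{\lambda_i}\Big|^2\ \widetilde\E\Big[\prod_{j=1}^lp_{\Sigma_j}(|\lambda_j|^2)\cdot\E\prod_{j=1}^l\big|\det(I-Z_l/\lambda_j)\big|^2\Big].
\end{equation}
Here $\widetilde\E$ is a probability average over successive compressions $\Sigma=\Sigma_1,\dots,\Sigma_{l+1}$, and $Z_l$ is the square Gaussian matrix with column covariance $\Sigma_{l+1}$.

By interlacing, every $\Sigma_j$ satisfies the hypotheses with $m(1+o(1))$ in place of $m$, uniformly in the compressions. So it suffices to evaluate the bracket with the original $c_i$. Put $\lambda_j=1+w_j/\sqrt m$, with $w_j$ in a compact set.

The function $p_\Sigma$ is the density of $\sum c_i^2\mathsf e_i$, with independent standard exponentials $\mathsf e_i$. After normalisation, the characteristic function of this sum has modulus $\prod_i(1+mc_i^4s^2)^{-1/2}$, which is eventually at most $(1+s^2/4)^{-2}$. Fourier inversion and the central limit theorem give
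\[
m^{-1/2}p_\Sigma(|\lambda_j|^2)\to(2\pi)^{-1/2}e^{-2(\re w_j)^2}.
\]

For the determinants we use the duality
\[
\E\prod_{j=1}^l|\det(I-\mathsf C\Gamma/\lambda_j)|^2=\E\prod_i\det\big(I_l+c_i^2\Lambda^{-1}Q\bar\Lambda^{-1}Q^*\big),
\]
where $\Lambda=\diag(\lambda_j)$ and $Q$ is standard of size $l\times l$. It follows from the dual Cauchy identity and the Ginibre averages of Schur functions in \cite{FR}: both sides equal
\[
\sum_\mu h_\mu\, s_\mu(c_1^2,\dots,c_n^2)\,|s_{\mu'}(\Lambda^{-1})|^2,
\]
with $h_\mu$ the product of the hook lengths. Replace $Q$ by $m^{1/4}Q$ in the integral, and put $\mathbf w=\diag(w_j)$. The right-hand side of the duality, divided by $m^{l^2/2}$, converges to
\[
\int\exp\Big(-\tr(\mathbf wQQ^*)-\tr(Q\bar{\mathbf w}Q^*)-\frac12\tr(QQ^*)^2\Big)\prod_{i,j}dA(Q_{ij}).
\]
Pointwise convergence of the integrand follows by expanding the logarithm, since $m^{3/2}\sum c_i^6\to0$. For domination we use Weyl's inequalities and $\log(1+y)\le y-y^2/(2+2y)$. They bound the integrand by
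\[
\prod_j\exp\Big(Cq_j-\frac{cq_j^2}{1+o(1)q_j}\Big),
\]
where $q_j$ are the eigenvalues of $QQ^*$.

The powers of $m$ in \eqref{corr} add up to $-l(l-1)/2+l/2+l^2/2=l$, which cancels the Jacobian of the rescaling. So the rescaled correlation functions converge locally uniformly to limits independent of $\mathsf C$. The choice $\mathsf C=I/\sqrt n$ identifies them as those of \eqref{kernel}. These correlation functions determine the process, which completes the proof.
\end{proof}

\subsection{The boundary Ginibre point field}

The regularisation $\eta_0$ will be removed with the following lemma. It replaces the usual polynomial bound on the least singular value.

\begin{lem}\label{Lem_soft}
Let $u_N\le v_N$ be random subharmonic functions on discs exhausting $\C$, with $v_N$ smooth. Suppose that $v_N(w)-u_N(w)\to0$ in probability for each $w$, and that $\int\varphi\,\Delta v_N\,dA$ is tight for each $\varphi\in C_c^\infty(\C)$. Then $v_N-u_N\to0$ in $L^1_{\rm loc}$, in probability.
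\end{lem}

\begin{proof}
Fix $R>0$ and $c,\varsigma\in(0,1)$. Let $\mathcal G$ be the set of $|w|<R+1$ where $v_N-u_N\le c$. With probability tending to one, $\mathcal G$ covers at least half of every disc of radius $\varsigma$ centred in $\{|w|<R\}$. Let $\mathcal M$ denote the mean over discs of radius $\varsigma$. Since $\mathcal Mu_N\ge u_N$, on $\mathcal G$ we have
\[
\mathcal M(v_N-u_N)\le\mathcal Mv_N-v_N+c.
\]
Integrating over $\mathcal G$, we get
\[
\frac12\int_{|w|<R}(v_N-u_N)\,dA\le C\varsigma^2\int_{|w|<R+2}\Delta v_N\,dA+c\,(R+1)^2.
\]
Now let $c$ and $\varsigma$ tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_pencil}]
We work with $L_{a(z)}$, whose determinant has the same zeros as $\det L(z)$. Put $t=N^{-\gamma}$ with $\gamma>0$ small, and then choose $\eps$ much smaller than $\gamma$. We write $\Phi$ for the map of $a(z_0)$, and $y=z-z_0=O(N^{-1/2})$.

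Let $e$ be the tuple of the $2k^2$ matrices $E_{pq}/\sqrt2$ and $iE_{pq}/\sqrt2$, where $E_{pq}$ are the matrix units. Tensored with new GUE matrices, it produces a $kN\times kN$ Ginibre matrix $W$ with entries of variance $1/N$. For this tuple, $\Phi_e(B)=(\tr B)I$ and $\Psi_e=0$.

\medskip\noindent\textit{Step 1. Exchange of the noise.} By Lemma~\ref{Lem_Lind} we may pass to GUE matrices at a cost $o(1)$ in $\E\mathcal F$. For $0\le u\le t$ consider the tuples
\[
\big(\sqrt{1-u}\;a(z),\ \sqrt{x_u}\,e\big),\qquad x_u:=1/\tr V_u,
\]
with $V_u$ as in Lemma~\ref{Lem_free}. The function $x_u=u/\sigma+O(u^2)$ is analytic at $u=0$. For $u>0$ we have $(1-u)\Phi(V_u)+x_u(\tr V_u)I=V_u$, so these tuples have $r=1$ at $z_0$. Differentiating this fact in $u$ gives $\tr U\dot\Phi_{00}(V)=0$ for their Perron vectors. Hence $\tr U\dot\Phi_{ww'}(V)=O(N^{-1/2})$. By Lemma~\ref{Lem_gauss}, the total change of $\E\mathcal F$ is $O(tN^{C\eps})=o(1)$.

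\medskip\noindent\textit{Step 2. Exchange of the dependence on $z$.} Let $\hat U,\hat V$ be the Perron vectors at $u=t$. Define $\mu$ by
\[
\mu\,x_t\tr\hat U\tr\hat V=(1-t)\sum_i\tr\big(\hat Ua_i'(z_0)\hat Va_i(z_0)^*\big).
\]
By first order perturbation theory, the right-hand side tends to $\partial r(z_0)$. So $t\mu\to\partial r(z_0)$. For $0\le u\le1$ consider
\[
\big(\sqrt{1-t}\;a(z_0+(1-u)y),\ \sqrt{x_t}\,(1+u\mu y)\,e\big).
\]
Since $x_t\mu=O(1)$, both $\cS_{ww'}-\cS_{00}$ and $\dot\cS_{ww'}$ are $O(N^{-1/2})$. By the choice of $\mu$, the terms linear in $y$ and $\bar y'$ cancel in $\tr\hat U\dot\Phi_{ww'}(\hat V)$, which is therefore $O(N^{-1}/t)$. By Lemma~\ref{Lem_gauss}, the change of $\E\mathcal F$ is again $o(1)$.

We have shown that every functional \eqref{F} has the same expectation, up to $o(1)$, for the original matrix and for
\[
L^{\rm ref}(z)=L'-\sqrt{x_t}\,(1+\mu y)\,W.
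\]
Here $L'$ is the GUE matrix \eqref{La} of the tuple $\sqrt{1-t}\,a(z_0)$. It is independent of $W$ and does not depend on $z$.

\medskip\noindent\textit{Step 3. Zeros of the reference determinant.} Let $H'$ be the Hermitisation of $L'$. We use two results of Bandeira, Boedihardjo and van Handel \cite[Section 2]{BBH}, in our normalisation. With probability tending to one, the spectrum of $H'$ lies within $CN^{-1/4}\log N$ of that of $H'^{\free}$. Moreover, for smooth $f$,
\[
\big|\E N^{-1}\Tr f(H')-\tr\sfE f(H'^{\free})\big|\lesssim N^{-1}\|f\|_{W^{6,1}}.
\]
Also, $N^{-1}\Tr f(H')$ has standard deviation $O(\|f'\|_\infty/N)$, by the Gaussian Poincar\'e inequality.

We apply these facts to $x^{-2}$ and $x^{-4}$, cut off smoothly at $|x|\asymp t^2$ and at large $|x|$. By Lemma~\ref{Lem_free}, the singular values of $\mathsf C=\sqrt{x_t/N}\,L'^{-1}$ satisfy, with probability tending to one,
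\[
\sum c_i^2=1+O(N^{-1+C\gamma}),\qquad \sum c_i^4\sim\frac{\kappa}{Nt^2},\qquad \max c_i^2\lesssim N^{-1+3\gamma}.
\]
So Lemma~\ref{Lem_product} applies conditionally on $L'$, with $\Gamma=\sqrt NW$ and $m\sim Nt^2/\kappa$.

The zeros of $\det L^{\rm ref}$ are the points where $\lambda=(1+\mu y)^{-1}$ is an eigenvalue of $\mathsf C\Gamma$. Locally uniformly, $\sqrt m(\lambda-1)=(1+o(1))w$, with $w$ as in \eqref{w}. Hence these zeros converge to the boundary Ginibre point field.

\medskip\noindent\textit{Step 4. Small singular values of the reference matrix.} Let $f_\eta(x)$ be the expectation of $v_\eta$ for $L=L'-\sqrt x\,W$, and put $\hat\rho(\eta)=N^{-1}\Tr\eta(L^*L+\eta^2)^{-1}$. The heat equation gives
\[
f_\eta'(x)=N\,\E\hat\rho(\eta)^2.
\]
Put $x=x_t|1+\mu y|^2$ and $x_*=N^{-1/2}$, so that $x=x_t+O(x_*)$. Since $v_\eta$ is plurisubharmonic in $L$ and $W$ is rotation invariant, $f_\eta(x-x_*+q)$ is a convex function of $\log q$. With $\eta_1=N^{-3/4}$, it follows that for $\eta\le\eta_1$,
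\[
x_*f_\eta'(x)\le f_\eta(x+2x_*)-f_\eta(x)\le\big(f_{\eta_1}(x+2x_*)-f_{\eta_1}(x)\big)+\big(f_{\eta_1}(x)-f_\eta(x)\big).
\]

All the tuples involved are near-critical. Lemma~\ref{Lem_local}, with arbitrarily small exponent, gives $\hat\rho(\eta_1)\prec N^{-1/4}$. The first bracket is thus at most $N^{o(1)}$. The second is at most $N^{o(1)}|\log\eta|$, because
\[
v_{\eta_1}-v_\eta\lesssim\big(1+\log(\eta_1/\eta)\big)N\eta_1\hat\rho(\eta_1).
\]
Hence $\E\hat\rho(\eta)^2\le N^{-1/2+o(1)}|\log\eta|$ for all $\eta\le\eta_1$. Uniformly for bounded $w$, the reference matrix therefore satisfies
\begin{equation}\label{Wegner}
\E(v_{2\eta_0}-v_0)=2N\int_0^{2\eta_0}\E\hat\rho(\eta)\,d\eta\le N^{-\eps+o(1)}.
\end{equation}

\medskip\noindent\textit{Step 5. Conclusion.} For $\varphi\in C_c^\infty(\C)$, the sum of $\varphi$ over the rescaled zeros equals $\int\Delta\varphi\,v_0\,dA$. By Step 3 and \eqref{Wegner}, the variable $\int\Delta\varphi\,v_{\eta_0}\,dA$ for the reference matrix converges in distribution to the linear statistic of the boundary Ginibre point field. By Steps 1 and 2, the same holds for the original matrix. In particular, these variables are tight.

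Next we use the second type of measure $\varrho$. Together with \eqref{Wegner}, it shows that $v_{2\eta_0}(w)-v_{\eta_0}(w)\to0$ in probability for the original matrix. If this difference is less than $\log(5/2)$, then every singular value $s$ of $L_{a(z)}$ exceeds $\eta_0$. In that case
\[
v_{\eta_0}-v_0=\sum_s\log\Big(1+\frac{\eta_0^2}{s^2}\Big)\le\sum_s\log\Big(1+\frac{3\eta_0^2}{s^2+\eta_0^2}\Big)=v_{2\eta_0}-v_{\eta_0}.
\]
Both $v_0$ and $v_{\eta_0}$ are subharmonic in $w$. Lemma~\ref{Lem_soft} now gives $v_{\eta_0}-v_0\to0$ in $L^1_{\rm loc}$, in probability. Thus all smooth, compactly supported linear statistics of the zeros converge in distribution to those of the boundary Ginibre point field. This proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABK} G. Akemann, S.-S. Byun and N.-G. Kang. A non-Hermitian generalisation of the Marchenko-Pastur distribution: from the circular law to multi-criticality. arXiv:2004.07626.

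\bibitem{BBH} A. S. Bandeira, M. T. Boedihardjo and R. van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.} 234, 2023.

\bibitem{BS} A. Borodin and C. D. Sinclair. The Ginibre ensemble of real random matrices and its scaling limits. \emph{Comm. Math. Phys.} 291, 2009.

\bibitem{Bulk} Bulk universality for polynomials of Wigner matrices. Preprint, arXiv:2612.10014.

\bibitem{BN} S.-S. Byun and K. Noda. Scaling limits of complex and symplectic non-Hermitian Wishart ensembles. arXiv:2402.18257.

\bibitem{CCEJ} A. Campbell, G. Cipolloni, L. Erd\H os and H. C. Ji. On the spectral edge of non-Hermitian random matrices. arXiv:2404.17512.

\bibitem{CES} G. Cipolloni, L. Erd\H os and D. Schr\"oder. Edge universality for non-Hermitian random matrices. \emph{Probab. Theory Related Fields} 179, 2021.

\bibitem{ETH} G. Cipolloni, L. Erd\H os and D. Schr\"oder. Eigenstate thermalization hypothesis for Wigner matrices. \emph{Comm. Math. Phys.} 388, 2021.

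\bibitem{CKMYZ} B. Collins, Y. Kitagawa, A. Miyagawa, W. Yuan and P. Zhong. Brown measures and spectral convergence for arbitrary GUE polynomials. arXiv:2611.12785.

\bibitem{CGH} N. Cook, A. Guionnet and J. Husson. Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 58, 2022.

\bibitem{EKN} L. Erd\H os, T. Kr\"uger and Y. Nemish. Local laws for polynomials of Wigner matrices. \emph{J. Funct. Anal.} 278, 2020.

\bibitem{EKS} L. Erd\H os, T. Kr\"uger and D. Schr\"oder. Cusp universality for random matrices I: local law and the complex Hermitian case. \emph{Comm. Math. Phys.} 378, 2020.

\bibitem{EY} L. Erd\H os and H.-T. Yau. \emph{A dynamical approach to random matrix theory}. Amer. Math. Soc., 2017.

\bibitem{EH} D. E. Evans and R. H\o egh-Krohn. Spectral properties of positive maps on $C^*$-algebras. \emph{J. London Math. Soc.} 17, 1978.

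\bibitem{FR} P. J. Forrester and E. M. Rains. Matrix averages relating to Ginibre ensembles. \emph{J. Phys. A} 42, 2009.

\bibitem{Han1} Y. Han. Brown measure convergence for the spectrum of polynomials in Ginibre matrices. arXiv:2606.01664.

\bibitem{Han2} Y. Han. Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints. arXiv:2611.20657.

\bibitem{HKMV} J. W. Helton, I. Klep, S. McCullough and J. Vol\v ci\v c. Noncommutative polynomials describing convex sets. \emph{Found. Comput. Math.} 21, 2021.

\bibitem{HKV} J. W. Helton, I. Klep and J. Vol\v ci\v c. Geometry of free loci and factorization of noncommutative polynomials. \emph{Adv. Math.} 331, 2018.

\bibitem{KOV} P. Kopel, S. O'Rourke and V. Vu. Random matrix products: universality and least singular values. arXiv:1802.03004.

\bibitem{LS} J. O. Lee and K. Schnelli. Tracy-Widom distribution for the largest eigenvalue of real sample covariance matrices with general population. \emph{Ann. Appl. Probab.} 26, 2016.

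\bibitem{Leh} F. Lehner. Computing norms of free operators with matrix coefficients. \emph{Amer. J. Math.} 121, 1999.

\bibitem{LZ} D.-Z. Liu and L. Zhang. Critical edge statistics for deformed GinUEs. arXiv:2311.13227.

\bibitem{MO} A. Maltsev and M. Osman. Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries. arXiv:2310.11429.

\bibitem{MS} J. A. Mingo and R. Speicher. \emph{Free probability and random matrices}. Springer, 2017.

\bibitem{TV} T. Tao and V. Vu. Random matrices: universality of local spectral statistics of non-Hermitian matrices. \emph{Ann. Probab.} 43, 2015.

\bibitem{Vol} J. Vol\v ci\v c. Free Bertini's theorem and applications. \emph{Proc. Amer. Math. Soc.} 148, 2020.

\bibitem{vSW} P. von Soosten and S. Warzel. Random characteristics for Wigner matrices. \emph{Electron. Commun. Probab.} 24, 2019.

\end{thebibliography}

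\end{document}
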